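\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}\newcommand{\cO}{\mathcal O}\newcommand{\Nm}{\mathrm N}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\ff}{\mathfrak f}\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}\newcommand{\fr}{\mathfrak r}
\newcommand{\sy}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Eisenstein Hecke algebras and spins of primes}
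\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\ge 5$ be a prime. Assuming a standard conjecture on short character sums, we prove that Mazur's Eisenstein Hecke algebra has rank one for a proportion $1-1/p$ of the prime levels $N\equiv 1 \bmod p$, as predicted by Wake and Wang-Erickson. The proof works for every $p$ and has a power saving error term. It identifies Merel's number, and its generalizations due to Lecouturier, with products of spins of a prime above $N$ in a cyclotomic field, and shows that these invariants are jointly equidistributed. Under the same conjecture, we obtain density results for the Newton polygon of the Hecke algebra and for the $p$-class group of $\Q(N^{1/p})$.
\end{abstract}
\maketitle

\section{Introduction}

Let $p\ge5$ be a prime, and let $N$ vary over the primes congruent to $1$ modulo $p$. Write $\T_N$ for the completion of the cuspidal Hecke algebra of weight $2$ and level $\Gamma_0(N)$ at its Eisenstein maximal ideal above $p$. Mazur showed that the $\Z_p$-rank $g_N$ of $\T_N$ is positive, and he asked what can be said about it in general \cite[p.~140]{Maz77}. We are concerned with the distribution of $g_N$. The first prediction of the heuristic of Wake and Wang-Erickson \cite[\S1.7]{WWE20} is the following.

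\begin{conj}\label{conj-rank}
Among the primes $N\equiv1\bmod p$, those with $g_N=1$ have density $1-\frac1p$.
\end{conj}

We deduce this, for every $p$, from a conjecture about Dirichlet characters.

\begin{conj}[$C(m,k)$, for integers $m,k\ge 2$]\label{conj-C}
There is a $\delta>0$ such that
\[
\sum_{x\in J}\chi(x)\ll_{m,k} H^{1-\delta}
\]
for every $H\ge1$, every set $J$ of at most $H$ consecutive integers, and every nonprincipal Dirichlet character $\chi$ of order dividing $m$ whose modulus is squarefree and at most $H^k$.
\end{conj}

\begin{thm}[Corollary \ref{cor-rank}]\label{main}
If $C(p,(p-1)^2)$ holds, then there is a $\delta>0$ for which
\[
\#\{N\le X:\ N\equiv1\bmod p,\ g_N=1\}=\left(1-\tfrac1p\right)\pi(X;p,1)+O(X^{1-\delta}).
\]
\end{thm}

\begin{rem}
This falls short of an unconditional proof of Conjecture \ref{conj-rank}. The theorem of Burgess \cite{Bur63} gives $C(m,k)$ only for $k<4$. Because $J$ may lie anywhere, the conjecture is not known to follow from the zero-free half-plane of \cite{Ope26}, or from the generalized Riemann hypothesis. We use it exactly once, at the end of the proof of Proposition \ref{box}. It is the analogue for characters of order $m$ of the hypothesis assumed in \cite{FIMR13} and \cite{KM21}.
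\end{rem}

\begin{rem}
The literature on Mazur's question gives criteria for one level at a time. Merel \cite[Th\'eor\`eme~2]{Mer96} proved that
\begin{equation}\label{merel}
g_N=1\quad\Longleftrightarrow\quad M(N):=\prod_{k=1}^{(N-1)/2}k^k\ \text{ is not a $p$-th power modulo $N$.}
\end{equation}
Calegari and Emerton \cite{CE05} related $g_N$ to class groups, and Wake and Wang-Erickson \cite{WWE20} computed it through Massey products of flat cohomology classes. For criteria in higher rank, see \cite{Lec21} and \cite{LMP26}. We know of no result in the literature, even a conditional one, on how often the condition \eqref{merel} holds.
\end{rem}

\subsection{Applications to class groups}
Let $r_N$ be the $p$-rank of the class group of $\Q(N^{1/p})$. Lecouturier \cite{Lec18} and Schaefer and Stubley \cite{SS19} bound $r_N$ in terms of the numbers
\begin{equation}\label{Mi}
M_i(N):=\prod_{k=1}^{N-1}\prod_{a=1}^{k-1}k^{a^i}\qquad\text{for odd $i$ with $1\le i\le p-4$.}
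\end{equation}
Theorem \ref{main} is a special case of Theorem \ref{equi}. That theorem gives the joint equidistribution, modulo $p^s$-th powers for any $s$, of those $M_i(N)$ for which $p$ does not divide the Bernoulli number $B_{i+1}$. It has the following consequence.

\begin{thm}[Corollary \ref{cor-class}]
Suppose that $p$ is regular and that $C(p,(p-1)^2)$ holds. Among the primes $N\equiv1\bmod p$, those with $r_N=1$ have lower density at least $(1-\frac1p)^{(p-3)/2}$ and upper density at most $1-\frac1p$.
\end{thm}

\subsection{The method of the proof}
It is known from \cite{Lec18}, \cite{WWE20}, and \cite{SS19} that the $M_i(N)$ can be expressed through Gauss sums. We put this in the following form: up to $p^s$-th powers, $M_i(N)^{-1}$ is the reduction of $\Psi_i(\fn)$ modulo $\fn$, where $\fn\mid N$ is a prime of $\Q(\zeta_{p^s})$ and $\Psi_i$ is a Hecke character built from Jacobi sums. Stickelberger's theorem then turns the power residue symbol of $M_i(N)$ into a product of symbols $\sy{\sigma\pi}{\pi}$. These are higher order versions of the spins of Friedlander, Iwaniec, Mazur, and Rubin \cite{FIMR13}.

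Reciprocity relates the symbols for $\sigma$ and $\sigma^{-1}$, so the product could collapse. Voronoi's congruence shows that it does not collapse when $p\nmid B_{i+1}$.

To sum over primes we follow the strategy of \cite{FIMR13}, which rests on linear and bilinear sums and which Koymans and Milovic \cite{KM21} extended to products of quadratic spins. Cubic spins appear in \cite{KU25}.

\subsection{The contents of the paper}
The formula for $M_i(N)$ is proved in \S\ref{sec-jac}. In \S\ref{sec-spin} we define spins of arbitrary ideals and check the nondegeneracy mentioned above. Linear sums are estimated in \S\ref{sec-lin}, with the help of two counting lemmas from Appendix \ref{app}, and bilinear sums are estimated in \S\ref{sec-bil}. The conclusions are drawn in \S\ref{sec-concl}. Only \S\ref{sec-lin} and \S\ref{sec-concl} depend on Conjecture \ref{conj-C}.

\subsection{Notation}
Throughout, $m=p^s$ with $s\ge1$, and $\zeta$ is a primitive $m$-th root of unity. We set $K:=\Q(\zeta)$, $\cO:=\Z[\zeta]$, $n:=[K:\Q]\ge4$, and $G:=(\Z/m\Z)^\times$. For $t\in G$, the automorphism $\sigma_t$ sends $\zeta$ to $\zeta^t$. The absolute norm is $\Nm$. An $\alpha\in\cO$ is \emph{primary} if $\alpha\equiv1\bmod m^2$.

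The $m$-th power residue symbol $\sy{\alpha}{\fa}$ is defined for $\fa$ prime to $p$, and it is $0$ when $\alpha$ is not prime to $\fa$. It satisfies
\begin{equation}\label{equiv}
\sy{\sigma_t\alpha}{\sigma_t\fa}=\sy{\alpha}{\fa}^t.
\end{equation}
A primary element is an $m$-th power in the completion of $K$ at $p$. Hence the reciprocity law \cite[VI.8.3]{Neu99} gives, for primary $\alpha$ and nonzero $\beta\in\cO$,
\begin{equation}\label{recip}
\sy{\beta}{(\alpha)}=\sy{\alpha}{\fb},\qquad\text{where $\fb$ is the prime to $p$ part of $(\beta)$.}
\end{equation}

\subsection{Conventions}
Outside of the appendix, and except for moduli of characters, ideals are nonzero ideals of $\cO$ that are prime to $p$. Every power of a vanishing residue symbol, including the zeroth power, is $0$. Implied constants may depend on $m$, on the map $\Psi$ of \S\ref{sec-spin}, on the constants in Conjecture \ref{conj-C}, and on an arbitrarily small $\eps>0$.

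\section{Merel's number in terms of Jacobi sums}\label{sec-jac}

In this section $N=mf+1$ is a prime and $\fn$ is a prime of $K$ above $N$. We define a surjection $\log_\fn\colon\F_N^\times\to\Z/m\Z$ by $\sy{x}{\fn}=\zeta^{\log_\fn x}$, and we abbreviate it to $\log$. Since $m$ is odd, $\log(-1)=0$. We will use that
\begin{equation}\label{powersum}
\sum_{a\bmod m}a^j\equiv0\bmod m\qquad\text{for $1\le j\le p-2$.}
\end{equation}
Indeed, the sum is unchanged by multiplication by $t^j$ for $t\in G$, and some $t^j-1$ is a unit.

\begin{lemma}\label{M-M1}
One has $2\log M(N)=-3\log M_1(N)$.
\end{lemma}

\begin{proof}
Set $h:=(N-1)/2$, which is a multiple of $m$, and set $A:=\sum_{k=1}^h k^2\log k$. The summand of
\[
\log M_1=\sum_{k=1}^{N-1}\frac{k(k-1)}2\log k
\]
is invariant under $k\mapsto N-k$. Choosing the smaller member of each pair $\{k,N-k\}$ gives $\log M_1=A-\log M$. Choosing the even member and using \eqref{powersum} gives
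\[
\log M_1=\sum_{k=1}^h2k(2k-1)(\log k+\log2)=4A-2\log M.
\]
It remains to eliminate $A$.
\end{proof}

\begin{lemma}\label{factorials}
Set $\gamma(a):=\log\,(af)!$ for $0\le a\le m$. For odd $i$ with $1\le i\le p-4$,
\[
\log M_i(N)=-\sum_{a=1}^{m-1}a^i\gamma(a).
\]
\end{lemma}

\begin{proof}
By \eqref{powersum}, the class of $P(k):=\sum_{a=1}^{k-1}a^i$ modulo $m$ depends only on $k$ modulo $m$, and
\[
\sum_{a=1}^mP(a)=\sum_{b=1}^{m-1}(m-b)b^i\equiv0\bmod m.
\]
For $1\le a\le m$, the $k\in[1,N-1]$ congruent to $a$ are the $a+jm$ with $0\le j<f$. Since $a+jm\equiv-m(af-j)\bmod N$, the sum of their logarithms is $f\log m+\gamma(a)-\gamma(a-1)$. Therefore,
\[
\log M_i=\sum_{a=1}^mP(a)\bigl(\gamma(a)-\gamma(a-1)\bigr).
\]
Wilson's theorem gives $\gamma(m)=\gamma(0)=0$, so summation by parts finishes the proof.
\end{proof}

\subsection{Jacobi sums}\label{jacobi}
For a prime ideal $\fl$ and $1\le b\le m-2$, set
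\[
J_b(\fl):=-\sum_{x\in\cO/\fl,\ x\ne0,1}\sy{x}{\fl}^{-b}\sy{1-x}{\fl}^{-1},
\]
and extend $J_b$ multiplicatively to all ideals. For $0<t<m$ prime to $p$, set
\[
\theta_b(t):=\lfloor (b+1)t/m\rfloor-\lfloor bt/m\rfloor.
\]
The theorems of Stickelberger and Weil \cite{Wei52} state that
\begin{equation}\label{weil}
(J_b(\fa))=\prod_t(\sigma_t^{-1}\fa)^{\theta_b(t)}\quad\text{for all $\fa$,}\qquad
J_b((\alpha))=\prod_t(\sigma_t^{-1}\alpha)^{\theta_b(t)}\quad\text{for primary $\alpha$.}
\end{equation}
For odd $i$ with $1\le i\le p-4$, we define
\[
\Psi_i(\fa):=\prod_{a=1}^{m-1}\bigl(J_1(\fa)\cdots J_{a-1}(\fa)\bigr)^{a^i}.
\]

\begin{prop}\label{M-Psi}
The element $\Psi_i(\fn)$ is prime to $\fn$, and $\sy{\Psi_i(\fn)}{\fn}=\zeta^{-\log_\fn M_i(N)}$.
\end{prop}

\begin{proof}
Modulo $\fn$, the binomial theorem gives
\[
J_b(\fn)\equiv-\sum_{x\in\F_N}x^{N-1-bf}(1-x)^{N-1-f}\equiv(-1)^{bf}\binom{N-1-f}{bf}\equiv\binom{(b+1)f}{f}.
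\]
Hence $J_1(\fn)\cdots J_{a-1}(\fn)\equiv(af)!/(f!)^a\not\equiv 0$, and
\[
\log\Psi_i(\fn)=\sum_{a=1}^{m-1}a^i\gamma(a)-\gamma(1)\sum_{a=1}^{m-1}a^{i+1}.
\]
We conclude by \eqref{powersum} and Lemma \ref{factorials}.
\end{proof}

\section{Spins of ideals}\label{sec-spin}

\subsection{The setup}\label{setup}
Let $c\colon G\to\Z_{\ge0}$ be a function with $c(1)=0$. A completely multiplicative map $\Psi$ from ideals to $\cO$ has \emph{type $c$} if
\[
(\Psi(\fa))=\prod_{t\in G}(\sigma_t\fa)^{c(t)}\quad\text{for all $\fa$,}\qquad
\Psi((\alpha))=\prod_{t\in G}(\sigma_t\alpha)^{c(t)}\quad\text{for primary $\alpha$.}
\]
We say that $\Psi$ is \emph{nondegenerate} if the function
\[
e\colon G\to\Z/m\Z,\qquad e(t):=c(t)+t^{-1}c(t^{-1}),
\]
is not identically zero. Note that $e(1)=e(-1)=0$.

Set $[\fa,\fb]:=\sy{\Psi(\fa)}{\fb}$ if $\fb$ is prime to $\sigma_t\fa$ for every $t\ne1$, and set $[\fa,\fb]:=0$ otherwise. In the first case $[\fa,\fb]$ is a root of unity, and the condition for this case is symmetric in $\fa$ and $\fb$. The symbol is completely multiplicative in each variable. We define the \emph{spin} $S(\fa)$ and a symmetric pairing by
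\[
S(\fa):=[\fa,\fa],\qquad\langle\fa,\fb\rangle:=[\fa,\fb]\,[\fb,\fa],
\]
so that
\begin{equation}\label{twisted}
S(\fa\fb)=S(\fa)S(\fb)\langle\fa,\fb\rangle\qquad\text{for all $\fa$ and $\fb$.}
\end{equation}

\begin{lemma}\label{formulas}
For primary $\alpha$ and every $\fb$,
\[
S((\alpha))=\prod_{t\ne1}\sy{\sigma_t\alpha}{(\alpha)}^{c(t)}\qquad\text{and}\qquad
\langle(\alpha),\fb\rangle=\prod_{t\ne1}\sy{\alpha}{\sigma_t\fb}^{e(t)}.
\]
\end{lemma}

\begin{proof}
In each formula the two sides vanish simultaneously, so we assume that they are nonzero. The first formula is then the definition. For the second, \eqref{equiv} and \eqref{recip} give, respectively,
\[
[(\alpha),\fb]=\prod_{t\ne1}\sy{\alpha}{\sigma_t^{-1}\fb}^{tc(t)}\qquad\text{and}\qquad
[\fb,(\alpha)]=\prod_{t\ne1}\sy{\alpha}{\sigma_t\fb}^{c(t)}.\qedhere
\]
\end{proof}

Let $I$ be the set of odd $i$ with $1\le i\le p-4$ for which $p\nmid B_{i+1}$. Since $B_2=\frac16$, it contains $1$.

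\begin{prop}\label{nondeg}
Let $(k_i)_{i\in I}$ be integers in $[0,m)$ that are not all zero. Then $\Psi:=\prod_{i\in I}\Psi_i^{k_i}$ has a type in the sense of \ref{setup} and is nondegenerate.
\end{prop}

\begin{proof}
By \eqref{weil}, the map $\Psi_i$ has the type $c_i$ given by
\[
c_i(t^{-1})=\sum_{a=1}^{m-1}a^i\lfloor at/m\rfloor\qquad\text{for $0<t<m$ prime to $p$;}
\]
in particular, $c_i(1)=0$. The number $u_i:=B_{i+1}/(i+1)$ is a $p$-adic unit for $i\in I$. Voronoi's congruence \cite[15.2.3]{IR90} states that the displayed sum is congruent to $u_i(t-t^{-i})$ modulo $m$. Consequently, the function attached to $\Psi$ is
\[
e(t)=\sum_{i\in I}k_iu_i\,(1+t^{-1}-t^i-t^{-i-1}).
\]
Let $\Delta\subset G$ be the subgroup of order $p-1$. The sum $\sum_{t\in\Delta}t^j$ vanishes in $\Z/m\Z$ unless $p-1$ divides $j$. The elements of $I$ are odd and lie in $[1,p-4]$, so
\[
\sum_{t\in\Delta}e(t)t^{-i}=-(p-1)k_iu_i\qquad\text{for $i\in I$.}
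\]
One of these values is nonzero, and hence so is $e$.
\end{proof}

\section{Linear sums of spins}\label{sec-lin}

In this section and the next, $\Psi$ is nondegenerate of type $c$. We fix a $t_0\in G$ with $e(t_0)\ne0$. Since $G$ is cyclic and $t_0\ne\pm1$, the order of $t_0$ is at least $3$.

\subsection{Lines in $\cO$}\label{lines}
We identify $\cO$ with $\Z^n$ by means of the basis $1,\zeta,\dots,\zeta^{n-1}$, and we write its elements as $x+\beta$ with $x\in\Z$ and $\beta=x_1\zeta+\dots+x_{n-1}\zeta^{n-1}$. For a two element subset $E=\{t,t'\}$ of $G$, set $L_E:=(\sigma_t\beta-\sigma_{t'}\beta)^2$. Let
\[
D(\beta):=\prod_EL_E,\qquad D'(\beta):=\sum_E\prod_{E'\ne E}L_{E'}.
\]
By Galois invariance, $D$ and $D'$ lie in $\Z[x_1,\dots,x_{n-1}]$.

Suppose that $D(\beta)\ne0$. Let $g(\beta)$ be the product of the primes $\ell\ne p$ that divide both $D(\beta)$ and $D'(\beta)$. For $t\ne1$, let $\fc_t$ be the prime to $p$ part of $(\sigma_t\beta-\beta)$. For a prime $\ell\ne p$ dividing $D(\beta)$, define a function on $\Z$ of period $\ell$ by the nonempty product
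\[
\phi_\ell(x):=\prod_{t\ne1}\ \prod_{\fl\mid\ell,\ \fl\mid\fc_t}\sy{x+\beta}{\fl}^{c(t)v_\fl(\fc_t)}.
\]

\begin{lemma}\label{on-line}
Suppose that $D(\beta)\ne0$.
\begin{enumerate}
\item[(a)] If $x+\beta$ is primary, then $S((x+\beta))=\prod_{\ell\mid D(\beta),\ \ell\ne p}\phi_\ell(x)$.
\item[(b)] If $\ell\mid D(\beta)$ and $\ell\nmid pg(\beta)$, then $\phi_\ell(x)=\chi_\ell(x+b_\ell)$ for an integer $b_\ell$ and a Dirichlet character $\chi_\ell$ modulo $\ell$ of order dividing $m$.
\item[(c)] If, in addition, $p\nmid v_\fl(\fc_{t_0})$ for some $\fl\mid\ell$, then $\chi_\ell$ is nonprincipal.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\alpha=x+\beta$ one has $\sigma_t\alpha\equiv\sigma_t\beta-\beta\bmod\alpha$. By \eqref{recip}, $\sy{\sigma_t\alpha}{(\alpha)}=\sy{\alpha}{\fc_t}$, so Lemma \ref{formulas} gives the claim.

(b) Each prime above $\ell$ divides exactly one $L_E$, because a prime dividing two of them divides $D'(\beta)$. Thus the reduction modulo $\ell$ of $\prod_t(T-\sigma_t\beta)\in\Z[T]$ has exactly one multiple root. By its uniqueness, this root is the class of an integer $b_\ell$. If $\fl\mid\ell$ divides some $\fc_t$, then $\beta\bmod\fl$ is a multiple root, so $\beta\equiv b_\ell\bmod\fl$. We may therefore replace $\beta$ by $b_\ell$ in the definition of $\phi_\ell$. It remains to note that the restriction of $\sy{\cdot}{\fl}$ to $\Z$ is a Dirichlet character modulo $\ell$.

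(c) Suppose that $\sigma_u\fl\mid\fc_t$. Then $\fl$ divides $L_{\{t/u,\,1/u\}}$, and it also divides $L_{\{1,t_0\}}$, so these two subsets agree. Hence $(u,t)$ is $(1,t_0)$ or $(t_0^{-1},t_0^{-1})$. Since $t_0\ne t_0^{-1}$, the case $t=t_0$ shows that the decomposition group of $\fl$ is trivial. Thus $\cO/\fl=\F_\ell$, and $\sy{\cdot}{\fl}$ has order $m$ on $\F_\ell^\times$.

Moreover, $\fc_{t_0^{-1}}=\sigma_{t_0}^{-1}\fc_{t_0}$. With $v:=v_\fl(\fc_{t_0})$, formula \eqref{equiv} therefore gives, for $y\in\Z$,
\[
\chi_\ell(y)=\sy{y}{\fl}^{vc(t_0)}\sy{y}{\sigma_{t_0}^{-1}\fl}^{vc(t_0^{-1})}=\sy{y}{\fl}^{ve(t_0)}.
\]
The exponent $ve(t_0)$ is nonzero in $\Z/m\Z$.
\end{proof}

For the rest of the section we assume $C(m,n^2)$, with an exponent $\delta_0\le1$.

\begin{prop}\label{box}
Let $Y\ge1$, let $\mathcal B\subset[-Y,Y]^n$ be a product of intervals, and let $q$ be a positive multiple of $p$. If $w\colon\cO/q\cO\to\mathbb C$ is bounded by $1$ and is supported on primary elements, then
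\[
\sum_{\alpha\in\mathcal B\cap\cO}w(\alpha)S((\alpha))\ll q\,Y^{n-\delta_0/3}.
\]
\end{prop}

\begin{proof}
We may assume that $Y$ is large and that $q\le Y$. Set $Z:=Y^{\delta_0/2}$. Call $\beta$ \emph{good} if
\begin{enumerate}
\item[(i)] $D(\beta)\ne0$ and $g(\beta)\le Z$, and
\item[(ii)] $p\nmid v_\fl(\fc_{t_0})$ for some prime $\fl\nmid qg(\beta)$.
\end{enumerate}
By Lemmas \ref{count-gcd} and \ref{count-power}, the $\beta$ that are not good contribute $O(Y^{n+\eps}/Z)$.

Fix a good $\beta$, set $q':=qg(\beta)$, and let $Q$ be the product of the primes that divide $D(\beta)$ but not $q'$. Apply Lemma \ref{on-line} and the Chinese remainder theorem. On each progression $x=x_0+q'y$, the summand is a constant of absolute value at most $1$ times $\chi(x+b)$. Here $b$ is an integer, and $\chi=\prod_{\ell\mid Q}\chi_\ell$ is a nonprincipal character modulo the squarefree $Q$, of order dividing $m$. Since $q'$ is prime to $Q$, we have $\chi(x+b)=\chi(q')\chi(y+b')$ for some integer $b'$.

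The variable $y$ runs over at most $3Y$ consecutive integers. Also $Q\le|D(\beta)|\ll Y^{n(n-1)}$, so $Q\le(3Y)^{n^2}$. By $C(m,n^2)$, each progression contributes $O(Y^{1-\delta_0})$. There are $O(Y^{n-1})$ choices of $\beta$ and at most $qZ$ progressions for each, so the good $\beta$ contribute $O(qY^{n-\delta_0/2})$.
\end{proof}

\subsection{Representatives of ray classes}\label{reps}
In each ray class of $K$ modulo $m^2$, fix a prime $\fr$ of degree one. Let $R$ be the product of $p$ and of the norms of these primes. We write $\sum^*$ for a sum over ideals prime to $R$.

\begin{prop}\label{typeI}
Set $\theta:=\delta_0/(9n^2)$. Uniformly in the ideal $\fd$,
\[
\sideset{}{^*}\sum_{\Nm\fa\le X,\ \fd\mid\fa}S(\fa)\ll X^{1-\theta}.
\]
\end{prop}

\begin{proof}
Set $Y:=X^{1/n}$ and $\eta:=\delta_0/(9n)$. The trivial bound $O(X/\Nm\fd)$ allows us to assume that $\Nm\fd\le Y^\eta$. We may also restrict $\fa$ to the ray class inverse to that of a fixed $\fr$, so that $\fa\fr=(\alpha)$ with $\alpha$ primary. The numbers $S(\fr)$, $\langle\fr,\fr\rangle$, and $\langle\fa,\fr\rangle$ are roots of unity, so \eqref{twisted} gives
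\[
S(\fa)=w(\alpha)S((\alpha)),\qquad\text{where}\quad w(\alpha):=\overline{S(\fr)}\,\langle\fr,\fr\rangle\,\overline{\langle(\alpha),\fr\rangle}.
\]
Set $w(\alpha):=0$ unless $\alpha$ is primary, $\fr\fd\mid\alpha$, and $(\alpha)\fr^{-1}$ is prime to $R$. By Lemma \ref{formulas}, $w$ is periodic modulo $q:=m^2R^2\,\Nm\fd\ll Y^\eta$.

The primary units form a torsion-free subgroup of finite index in $\cO^\times$. By \cite[VI.3]{Lan94}, this group has a fundamental domain in $(K\otimes\mathbb R)^\times$ that is a cone, and whose part $\mathcal D$ of norm at most $1$ is bounded with Lipschitz parametrizable boundary. We have to sum $w(\alpha)S((\alpha))$ over the $\alpha\in\cO$ that lie in $(\Nm\fr)^{1/n}Y\mathcal D$.

Tile $K\otimes\mathbb R$ by cubes of side $Y^{1-\eta}$. The cubes that meet the boundary of this region contain $O(Y^{n-\eta})$ elements of $\cO$ in total. We apply Proposition \ref{box} to each of the $O(Y^{n\eta})$ cubes inside the region. The result is
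\[
\ll Y^{n-\eta}+Y^{n+(n+1)\eta-\delta_0/3}\ll Y^{n-\eta}=X^{1-\theta}.\qedhere
\]
\end{proof}

\section{Bilinear sums of spins}\label{sec-bil}

The results of this section are unconditional. The argument is modeled on \cite[\S21]{FI98} and \cite{FIMR13}.

\begin{lemma}\label{orth}
If some rational prime divides $\Nm(\fb\fb')$ exactly once, then
\[
\sum_{\Nm\fa\le A}\langle\fa,\fb\rangle\overline{\langle\fa,\fb'\rangle}\ll\Nm(\fb\fb')^nA^{1-1/n}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{formulas}, the summand is a ray class character modulo
\[
\ff:=m^2\prod_{t\ne1}\sigma_t(\fb\fb').
\]
Let $\fl$ be the prime factor of $\fb\fb'$ above the given rational prime. It has degree one, so its conjugates are distinct and $\sigma_{t_0}\fl$ divides $\ff$ exactly once. Choose an $\alpha$ that is a primitive root modulo $\sigma_{t_0}\fl$ and is congruent to $1$ modulo $\ff/\sigma_{t_0}\fl$. The character takes the value $\sy{\alpha}{\sigma_{t_0}\fl}^{\pm e(t_0)}\ne1$ at $(\alpha)$, so it is nonprincipal. Landau's estimate \cite{Lan18} bounds the sum by $O(\Nm\ff^{1/(n+1)+\eps}A^{1-2/(n+1)})$, which suffices.
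\end{proof}

\begin{prop}\label{typeII}
Set $k:=n(2n+1)$. For $A,B\ge1$ and complex numbers $u_\fa$, $v_\fb$ of absolute value at most $1$,
\[
\sum_{\Nm\fa\le A}\ \sum_{\Nm\fb\le B}u_\fa v_\fb S(\fa\fb)\ll(AB)^{1+\eps}\min(A,B)^{-1/(2k)}.
\]
\end{prop}

\begin{proof}
By \eqref{twisted}, it suffices to bound $\Sigma:=\sum\sum u_\fa v_\fb\langle\fa,\fb\rangle$. By symmetry, we may assume that $A\ge B$.

There are $O(B)$ squarefull integers up to $B^2$, so Lemma \ref{orth} applies to all but $O(B^{1+\eps})$ pairs $(\fb,\fb')$. The Cauchy--Schwarz inequality therefore gives
\[
|\Sigma|^2\ll A\sum_{\fb,\fb'}\Bigl|\sum_{\fa}\langle\fa,\fb\rangle\overline{\langle\fa,\fb'\rangle}\Bigr|\ll A^2B^{1+\eps}+A^{2-1/n}B^{2n+2}.
\]
Consequently,
\begin{equation}\label{lopsided}
\Sigma\ll AB^{1/2+\eps}\qquad\text{whenever $A\ge B^k$.}
\end{equation}

In general, H\"older's inequality and the multiplicativity of the pairing give
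\[
|\Sigma|^k\ll B^{k-1}\sum_\fb\Bigl|\sum_\fa u_\fa\langle\fa,\fb\rangle\Bigr|^k
=B^{k-1}\sum_{\Nm\fa\le A^k}\ \sum_{\Nm\fb\le B}u'_\fa v'_\fb\langle\fa,\fb\rangle,
\]
where $|v'_\fb|=1$ and $u'$ is the $k$-fold convolution of $u$, so that $u'_\fa\ll A^\eps$. Since $A^k\ge B^k$, the estimate \eqref{lopsided} applies to the last sum and shows that $|\Sigma|^k\ll(AB)^{k+\eps}B^{-1/2}$.
\end{proof}

\section{Conclusions for Hecke algebras and class groups}\label{sec-concl}

\begin{thm}\label{spin-primes}
Suppose that $C(m,n^2)$ holds. If $\Psi$ is nondegenerate, then there is a $\delta>0$ for which
\[
\sum_{\fn\ \mathrm{prime},\ \Nm\fn\le X}S(\fn)\ll X^{1-\delta}.
\]
\end{thm}

\begin{proof}
Let $\Lambda$ and $\mu$ be the von Mangoldt and M\"obius functions on ideals. By partial summation, it suffices to obtain a power saving in $\sum^*_{\Nm\fa\le X}\Lambda(\fa)S(\fa)$. Set $U:=X^{\theta/3}$, and use Vaughan's identity
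\[
\Lambda=\Lambda_{\le U}+\mu_{\le U}*\log\Nm-\mu_{\le U}*\Lambda_{\le U}*1+\mu_{>U}*\Lambda_{>U}*1,
\]
in which the subscripts restrict the norm.

The first term contributes $O(U^{1+\eps})$. By Proposition \ref{typeI} and partial summation, the next two contribute $O(U^2X^{1-\theta+\eps})=O(X^{1-\theta/3+\eps})$.

The last term gives $O(\log^2X)$ bilinear sums over dyadic ranges $\Nm\fa\asymp A$ and $\Nm\fb\asymp B$, with $A,B\gg U$, with $AB\ll X$, and with coefficients $O(X^\eps)$. The condition $\Nm(\fa\fb)\le X$ can be removed at the cost of a factor $\log X$ \cite[Lemma~13.11]{IK04}. By Proposition \ref{typeII}, this term contributes $O(X^{1+\eps}U^{-1/(2k)})$.
\end{proof}

For a prime $N\equiv1\bmod m$ and a prime $\fn\mid N$ of $K$, set
\[
\mathbf M(\fn):=(\log_\fn M_i(N))_{i\in I}\in(\Z/m\Z)^I.
\]
By \eqref{equiv}, $\mathbf M(\sigma_t\fn)=t\,\mathbf M(\fn)$. Thus, if $\Omega\subset(\Z/m\Z)^I$ is stable under multiplication by $G$, then the condition $\mathbf M(\fn)\in\Omega$ depends only on $N$.

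\begin{thm}\label{equi}
Suppose that $C(m,n^2)$ holds. There is a $\delta>0$ such that, for every $G$-stable $\Omega\subset(\Z/m\Z)^I$,
\[
\#\{N\le X:\ N\equiv1\bmod m,\ \mathbf M(\fn)\in\Omega\}=\frac{\#\Omega}{m^{\#I}}\,\pi(X;m,1)+O(X^{1-\delta}).
\]
\end{thm}

\begin{proof}
Let $(k_i)_{i\in I}$ and $\Psi$ be as in Proposition \ref{nondeg}. A prime of degree greater than one is fixed by some $\sigma_t\ne1$, so its spin is $0$. For a prime $\fn$ of degree one, Proposition \ref{M-Psi} gives
\[
S(\fn)=\zeta^{-\sum_ik_i\log_\fn M_i(N)}.
\]
By Theorem \ref{spin-primes}, every nontrivial character of $(\Z/m\Z)^I$ therefore has sum $O(X^{1-\delta})$ over the $\mathbf M(\fn)$ with $\fn$ of degree one and $\Nm\fn\le X$. Expand the indicator function of $\Omega$ in characters, and note that exactly $n$ primes $\fn$ lie above each $N$.
\end{proof}

\begin{cor}\label{cor-rank}
Suppose that $C(m,n^2)$ holds, and let $1\le r\le s$. There is a $\delta>0$ such that the number of primes $N\le X$ with $N\equiv1\bmod p^s$ for which $M(N)$ is a $p^r$-th power modulo $N$ is
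\[
p^{-r}\pi(X;p^s,1)+O(X^{1-\delta}).
\]
In particular, Theorem \ref{main} holds.
\end{cor}

\begin{proof}
By Lemma \ref{M-M1}, the condition is $\log_\fn M_1(N)\equiv0\bmod p^r$. Since $1\in I$, Theorem \ref{equi} applies. For the last claim, take $r=s=1$ and use \eqref{merel}.
\end{proof}

Mazur's question also concerns the Newton polygon of $\T_N$, that is, of a distinguished polynomial satisfied by a generator of the Eisenstein ideal.

\begin{cor}
Suppose that $C(m,n^2)$ holds for $m=p^3$. There is a set of relative density $\frac1p-\frac1{p^2}$ in the primes $N\equiv1\bmod p^3$ on which the Newton polygon of $\T_N$ has the three vertices $(0,v_p(N-1))$, $(1,1)$, $(g_N,0)$. In particular, $\T_N$ fails to be a domain for a positive proportion of levels.
\end{cor}

\begin{proof}
By Corollary \ref{cor-rank}, the $N$ for which $M(N)$ is a $p$-th power but not a $p^2$-th power have the stated density. They satisfy $g_N\ge2$ by \eqref{merel}. By \cite[1.4.2 and 1.5.3]{WWE20}, the conclusions hold whenever $v_p(N-1)\ge3$, $g_N\ge2$, and $M(N)$ is not a $p^2$-th power.
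\end{proof}

\begin{cor}\label{cor-class}
Suppose that $C(p,(p-1)^2)$ holds, and take densities among the primes $N\equiv1\bmod p$.
\begin{enumerate}
\item[(a)] The $N$ with $r_N\ge2$ have lower density at least $\frac1p$.
\item[(b)] If $p$ is regular, then the $N$ with $r_N=1$ have lower density at least $(1-\frac1p)^{(p-3)/2}$.
\item[(c)] Let $F_N$ be the degree $p$ subfield of $\Q(\zeta_N)$, and let $\omega$ be the mod $p$ cyclotomic character. The $N$ for which the $\omega^{-1}$-eigenspace of $\mathrm{Cl}(F_N(\zeta_p))[p]$ is cyclic have density $1-\frac1p$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) Calegari and Emerton \cite[Theorem~1.3]{CE05} proved that $r_N\ge2$ if $M(N)$ is a $p$-th power modulo $N$, so Corollary \ref{cor-rank} applies.

(b) Genus theory gives $r_N\ge1$. By \cite[1.1.2]{SS19}, if $p$ is regular and $r_N\ge2$, then one of the $(p-3)/2$ numbers \eqref{Mi} is a $p$-th power modulo $N$. Regularity also means that $I$ consists of all odd $i\in[1,p-4]$. Apply Theorem \ref{equi} with $m=p$ and $\Omega=(\F_p^\times)^I$.

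(c) By results of Lecouturier and of Wake and Wang-Erickson \cite[1.2.2]{WWE20}, this eigenspace is cyclic if and only if $g_N=1$.
\end{proof}

\appendix
\section{Counting exceptional lines}\label{app}

We keep the notation of \ref{lines}, and we let $\beta$ range over the elements with $|x_1|,\dots,|x_{n-1}|\le Y$. The first lemma is an instance of the geometric sieve of Ekedahl \cite{Eke91}.

\begin{lemma}\label{count-gcd}
For $1\le Z\le Y$, there are $O(Y^{n-1+\eps}/Z)$ elements $\beta$ with $D(\beta)=0$ or $g(\beta)>Z$.
\end{lemma}

\begin{proof}
Over $\mathbb C$, the space of the $\beta$ is the quotient of $\mathbb C^G$ by the diagonal, and the forms $\sigma_t\beta-\sigma_{t'}\beta$ are the differences of coordinates. Forms attached to distinct subsets $E$ are therefore not proportional, so $D$ and $D'$ are coprime polynomials. Their resultant $\rho\in\Z[x_2,\dots,x_{n-1}]$ with respect to $x_1$ is nonzero and lies in the ideal $(D,D')$. Only $O(Y^{n-2})$ elements $\beta$ satisfy $D\rho=0$.

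Fix $x_2,\dots,x_{n-1}$ with $\rho\ne0$. Since $g(\beta)$ divides $\rho$, it takes $O(Y^\eps)$ values $g$. The leading coefficient of $D$ as a polynomial in $x_1$ is the discriminant of $K$, which is a power of $p$ up to sign. Since $g$ is squarefree and prime to $p$, the condition $g\mid D(\beta)$ confines $x_1$ to $O(g^\eps)$ classes modulo $g$. Thus each $g>Z$ accounts for $O(Y^{1+\eps}/Z)$ values of $x_1$.
\end{proof}

\begin{lemma}\label{count-power}
Let $t\in G$ have order at least $3$, let $q\le Y$ be a positive multiple of $p$, and let $Z\le Y^{1/2}$. There are $O(Y^{n-2})$ elements $\beta$ such that $D(\beta)\ne0$, $g(\beta)\le Z$, and $p\mid v_\fl(\fc_t)$ for every prime $\fl\nmid qg(\beta)$.
\end{lemma}

\begin{proof}
Fix the value $g$ of $g(\beta)$. The ideal $(\sigma_t\beta-\beta)$ has norm $O(Y^n)$, and it has the form $\fa\fb^p$ with $\fa$ supported on the primes dividing $qg$. Since $qg\le Y^2$, Rankin's bound leaves $O(Y^\eps)$ choices for $\fa$. There are $O(Y^{n/p})$ choices for $\fb$. By the unit theorem, an ideal has $O(Y^\eps)$ generators all of whose conjugates are $O(Y)$.

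The kernel of $\beta\mapsto\sigma_t\beta-\beta$ is isomorphic to $\cO^{\sigma_t}/\Z$, whose rank is at most $n/3-1$. Each generator therefore comes from $O(Y^{n/3-1})$ elements $\beta$. Summing over $g$ gives $O(Y^{n/p+n/3-1/2+\eps})$ elements in all. This is $O(Y^{n-2})$ because $p\ge5$ and $n\ge4$.
\end{proof}

\begin{thebibliography}{FIMR13}
\bibitem[Bur63]{Bur63} D. A. Burgess, \emph{On character sums and $L$-series. II}, Proc. London Math. Soc. (3) \textbf{13} (1963), 524--536.
\bibitem[CE05]{CE05} F. Calegari and M. Emerton, \emph{On the ramification of Hecke algebras at Eisenstein primes}, Invent. Math. \textbf{160} (2005), 97--144.
\bibitem[Eke91]{Eke91} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.
\bibitem[FI98]{FI98} J. Friedlander and H. Iwaniec, \emph{The polynomial $X^2+Y^4$ captures its primes}, Ann. of Math. \textbf{148} (1998), 945--1040.
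\bibitem[FIMR13]{FIMR13} J. B. Friedlander, H. Iwaniec, B. Mazur, and K. Rubin, \emph{The spin of prime ideals}, Invent. Math. \textbf{193} (2013), 697--749.
\bibitem[IK04]{IK04} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem[IR90]{IR90} K. Ireland and M. Rosen, \emph{A classical introduction to modern number theory}, 2nd ed., Springer, 1990.
\bibitem[KM21]{KM21} P. Koymans and D. Z. Milovic, \emph{Joint distribution of spins}, Duke Math. J. \textbf{170} (2021), 1723--1755.
\bibitem[KU25]{KU25} P. Koymans and P. V. Uttenthal, \emph{Elliptic curves and spin}, 2025.
\bibitem[Lan18]{Lan18} E. Landau, \emph{Verallgemeinerung eines P\'olyaschen Satzes auf algebraische Zahlk\"orper}, Nachr. Ges. Wiss. G\"ottingen (1918), 478--488.
\bibitem[Lan94]{Lan94} S. Lang, \emph{Algebraic number theory}, 2nd ed., Springer, 1994.
\bibitem[Lec18]{Lec18} E. Lecouturier, \emph{On the Galois structure of the class group of certain Kummer extensions}, J. London Math. Soc. \textbf{98} (2018), 35--58.
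\bibitem[Lec21]{Lec21} E. Lecouturier, \emph{Higher Eisenstein elements, higher Eichler formulas and rank of Hecke algebras}, Invent. Math. \textbf{223} (2021), 485--595.
\bibitem[LMP26]{LMP26} J. Lang, K. M\"uller, and B. Palvannan, \emph{A new perspective on the rank of Mazur's Eisenstein Hecke algebra}, arXiv:2605.04195.
\bibitem[Maz77]{Maz77} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES \textbf{47} (1977), 33--186.
\bibitem[Mer96]{Mer96} L. Merel, \emph{L'accouplement de Weil entre le sous-groupe de Shimura et le sous-groupe cuspidal de $J_0(p)$}, J. Reine Angew. Math. \textbf{477} (1996), 71--115.
\bibitem[Neu99]{Neu99} J. Neukirch, \emph{Algebraic number theory}, Springer, 1999.
\bibitem[Ope26]{Ope26} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026.
\bibitem[SS19]{SS19} K. Schaefer and E. Stubley, \emph{Class groups of Kummer extensions via cup products in Galois cohomology}, Trans. Amer. Math. Soc. \textbf{372} (2019), 6927--6980.
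\bibitem[Wei52]{Wei52} A. Weil, \emph{Jacobi sums as ``Gr\"ossencharaktere''}, Trans. Amer. Math. Soc. \textbf{73} (1952), 487--495.
\bibitem[WWE20]{WWE20} P. Wake and C. Wang-Erickson, \emph{The rank of Mazur's Eisenstein ideal}, Duke Math. J. \textbf{169} (2020), 31--115.
\end{thebibliography}
\end{document}
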